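\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\bF}{\mathbf{F}}

\begin{document}

\title[Hardness of best rank-one approximation]{Almost polynomial hardness of best rank-one tensor approximation and generalizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that, under the exponential time hypothesis, no polynomial time method approximates the largest singular value of an $n\times n\times n$ tensor within a factor $n^{1/(\log\log n)^c}$, for some constant $c$. The gap version of the hypothesis excludes every factor $n^{o(1)}$. The proof uses the extremal functions of the hypercontractive inequality just beyond the critical noise rate. The same bounds are obtained for the $2\to4$ norm of a matrix and for the best separable state problem.
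\end{abstract}

\maketitle

\section{Introduction}

A best rank-one approximation of a real tensor is determined by a maximizer of the associated multilinear form over unit vectors. The maximum $\lambda^*$, known as the largest singular value or spectral norm, also measures how much a greedy method can gain by adding one rank-one term. For tensors of order three and higher, the standard tool for this problem is the \emph{higher-order power method} (HOPM), a form of alternating least squares~\cite{DeLathauwer}.

The convergence of this method is well understood. Uschmajew~\cite{Uschmajew} proved that the factors converge to a critical point for every tensor and every admissible starting guess, and Hu and Li~\cite{HuLi} supplied rates. These results do not say how the singular value found compares with $\lambda^*$. It is remarked in~\cite{Uschmajew} that producing a starting guess which certainly leads to $\lambda^*$ appears to be about as difficult as computing $\lambda^*$. One would therefore like to know how much must be lost by the HOPM with the best possible efficient initialization, or by any other efficient method.

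The known answers are far apart. For $n\times n\times n$ tensors, polynomial time algorithms lose a factor $O(\sqrt{n/\log n})$, see~\cite{HeLiZhang,So}. Hillar and Lim~\cite{HillarLim} showed that exact computation is NP-hard. Harrow and Montanaro~\cite{HarrowMontanaro} ruled out constant factors under the \emph{exponential time hypothesis} (ETH). Under the same hypothesis, Barak, Brand\~ao, Harrow, Kelner, Steurer, and Zhou~\cite{BBHKSZ} excluded the factor $\exp((\log n)^\alpha)$ in time $n^{(\log n)^\beta}$ whenever $2\alpha+\beta<1$. Their result concerns the $2\to4$ norm of a matrix, whose square is a special case of $\lambda^*$. To our knowledge, the resulting threshold of about $\exp(\sqrt{\log n})$ has remained the best worst-case bound for both problems. For recent algorithms for the $2\to4$ norm see~\cite{HopkinsTiegel}. Evidence that polynomial factors are necessary for general tensors rests on average-case conjectures, see for example~\cite{TangHanZhang}.

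In this paper, we raise the threshold to almost polynomial size. Under ETH, no polynomial time algorithm achieves the factor $n^{1/(\log\log n)^c}$, and the condition $2\alpha+\beta<1$ can be relaxed to $\alpha+\beta<1$. Under the gap version of ETH, the factor $n^\delta$ requires a running time whose exponent is nearly proportional to $1/\delta$, so that every factor $n^{o(1)}$ is excluded in polynomial time.

A reduction of this kind has to store $m$ Boolean unknowns in a vector with far fewer than $2^m$ entries, and it has to penalize unsatisfiable formulas by a factor exponential in $m$. We obtain both from the $L^2\to L^4$ hypercontractive inequality of Bonami and Beckner~\cite{Bonami,Beckner}. Slightly beyond the critical noise rate, the constant extremal function of one variable splits into two functions $\sqrt{1-p}\pm\sqrt p\,\sigma$ with $p$ small. In $m$ variables this gives $2^m$ extremal products. All of them are concentrated on degrees $O(pm)$, that is, on a space of dimension $\exp(O(pm\log(1/p)))$. We pass to a subspace that retains the products belonging to satisfying assignments. If the formula is far from satisfiable, the usual inductive proof of hypercontractivity, run in an order adapted to the given function, loses a factor $1-\Omega(p^2)$ in a constant fraction of its steps.

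Several ingredients have predecessors. The encoding of satisfiability by linear equations in unknown signs, and the birthday effect behind the exponent $p^2m$, appear in the work of Aaronson, Beigi, Drucker, Fefferman, and Shor~\cite{ABDFS}, on which~\cite{HarrowMontanaro,BBHKSZ} are based. There a constant gap is amplified by tensor powers, which is what limits the result to $\exp(\sqrt{\log n})$. Almost polynomial hardness was derived from the birthday effect for dense constraint satisfaction by Manurangsi and Raghavendra~\cite{ManurangsiRaghavendra}, and for the densest subgraph problem by Manurangsi~\cite{Manurangsi}. Our statement is modeled on theirs, but their theorems concern discrete optimization problems and are not used here. The truncation of nearly parallel product vectors is the idea of Schumacher compression~\cite{Schumacher}. The only nontrivial external result needed for the main theorem is a short form of the PCP theorem.

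Sec.~\ref{sec:rank-one} fixes notation and relates $\lambda^*$ to polynomials on the discrete cube. In Sec.~\ref{sec:hardness} we state the hypotheses and the PCP theorem, and then carry out the reduction. It ends with the main result, Theorem~\ref{th:main}. Sec.~\ref{sec:generalizations} extends the result to symmetric tensors, higher orders, and the $2\to4$ norm. By a second construction we also show there that it is equally hard to decide whether the elementary bound on $\lambda^*$ given by a matrix unfolding is nearly attained.

\section{Best rank-one approximation}\label{sec:rank-one}

This section describes the approximation problem, the tensors that will serve as hard instances, and the form of satisfiability they encode.

\subsection{Preliminaries}
For $\mF\in\R^{n\times n\times n}$ let
\[
F(x^1,x^2,x^3)=\sum_{i,j,k}\mF_{i,j,k}\,x^1_ix^2_jx^3_k,
\qquad
\lambda^*(\mF)=\max_{\|x^1\|=\|x^2\|=\|x^3\|=1}F(x^1,x^2,x^3),
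\]
where $\|\cdot\|$ is the Euclidean norm. The squared Frobenius error of a best rank-one approximation equals $\|\mF\|_{\mathsf F}^2-\lambda^*(\mF)^2$. Padding a tensor with zeros does not change $\lambda^*$.

An algorithm \emph{approximates $\lambda^*$ within a factor} $R=R(n)$ if, for every tensor with rational entries, it returns a number in $[\lambda^*/R,\lambda^*]$. This includes methods that return vectors, since $F$ can be evaluated at them. We write $L$ for the bit length of the input. Logarithms are natural, and $[m]=\{1,\dots,m\}$.

\subsection{Polynomials on the discrete cube}
For a finite set $U$, let $\mP(U)$ be the space of real functions on $\{-1,1\}^U$. Each of them is a multilinear polynomial
\[
f(\sigma)=\sum_{S\subseteq U}f_S\,\sigma^S,\qquad \sigma^S=\prod_{i\in S}\sigma_i .
\]
With $\E$ denoting the average over the cube, we put $\langle f,g\rangle=\E[fg]$ and $\|f\|_q=(\E|f|^q)^{1/q}$. The monomials are orthonormal. For $0<\rho<1$ the \emph{noise operator} is
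\[
N_\rho f=\sum_{S\subseteq U}\rho^{|S|}f_S\,\sigma^S .
\]
For a nonzero subspace $W\subseteq\mP(U)$ let
\[
\Lambda(W)=\max\{\|N_\rho f\|_4 : f\in W,\ \|f\|_2=1\}.
\]

Suppose that $W$ consists of polynomials of degree at most $t$. We identify the space of polynomials of degree at most $2t$ with $\R^n$ by means of the monomials, and let $\Pi$ be the orthogonal projector of this space onto $W$. A tensor $\mF_W\in\R^{n\times n\times n}$ is then defined by the trilinear form
\begin{equation}\label{eq:tensor}
F_W(f^1,f^2,f^3)=\E\bigl[(N_\rho\Pi f^1)\,(N_\rho\Pi f^2)\,f^3\bigr].
\end{equation}

\begin{proposition}\label{prop:tensor}
It holds $\lambda^*(\mF_W)=\Lambda(W)^2$.
\end{proposition}
\begin{proof}
The product $(N_\rho\Pi f^1)(N_\rho\Pi f^2)$ has degree at most $2t$, so the maximum over unit $f^3$ is its $L^2$ norm. By the Cauchy--Schwarz inequality, this is at most $\|N_\rho\Pi f^1\|_4\|N_\rho\Pi f^2\|_4\le\Lambda(W)^2$. Equality holds when $f^1=f^2$ is a maximizer in the definition of $\Lambda(W)$.
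\end{proof}

\subsection{Sign equations}
By a \emph{formula} $\varphi$ we mean a conjunction of $M$ clauses, each a disjunction of three literals. Let $u(\varphi)$ be the smallest number of clauses falsified by an assignment. A \emph{sign equation} in unknowns $s_i\in\{-1,1\}$ is an equation
\begin{equation}\label{eq:sign}
\sum_{i\in I}e_is_i=0,\qquad 1\le|I|\le6,\quad e_i\in\{-1,1\}.
\end{equation}

\begin{proposition}\label{prop:signs}
Given $\varphi$, one can compute in polynomial time a system $\mE$ of sign equations in $m=6M$ unknowns with the following properties.
\begin{enumerate}[\upshape(i)]
\item If $u(\varphi)=0$, then $\mE$ has a solution.
\item If $U\subseteq[m]$ and $m-|U|<u(\varphi)$, then the equations of $\mE$ with $I\subseteq U$ have no common solution.
\end{enumerate}
\end{proposition}
\begin{proof}
Each clause $C$ receives its own unknowns $s_{C,1},\dots,s_{C,6}$. The first three stand for the variables occurring in $C$, with $1$ meaning true. Let $e_{C,j}=-1$ if the $j$th literal is negated, and $e_{C,j}=1$ otherwise. The system contains the equations
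\begin{equation}\label{eq:clause}
e_{C,1}s_{C,1}+e_{C,2}s_{C,2}+e_{C,3}s_{C,3}+s_{C,4}+s_{C,5}-s_{C,6}=0 .
\end{equation}
It also contains $s_{C,6}-s_{C',6}=0$ for all $C\neq C'$, and $s_{C,j}-s_{C',j'}=0$ for every two distinct occurrences of the same variable.

When $s_{C,6}=1$, equation~\eqref{eq:clause} can be solved for $s_{C,4},s_{C,5}$ exactly if the sum of its first three terms is not $-3$, that is, if $C$ is satisfied. This proves~(i).

For~(ii), suppose there is a solution. The unknowns $s_{C,6}$ in $U$ are all equal, and after reversing all signs if necessary they equal $1$. The unknowns in $U$ that stand for the same variable are equal too, so they define a partial assignment. It satisfies every clause whose six unknowns lie in $U$. Fewer than $u(\varphi)$ clauses remain, which is a contradiction.
\end{proof}

\section{Hardness of approximation}\label{sec:hardness}

We first recall what is taken from complexity theory. The reduction itself is elementary and is given in full.

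\subsection{Exponential time hypotheses and short PCPs}
The following two standard hypotheses will be used.
\begin{itemize}
\item \emph{ETH}~\cite{IPZ}: there is $c_0>0$ such that no algorithm decides in time $O(e^{c_0M})$ whether $u(\varphi)=0$.
\item \emph{Gap-ETH}~\cite{DinurGap,ManurangsiRaghavendra}: there are $c_0,\varepsilon>0$ such that no algorithm distinguishes $u(\varphi)=0$ from $u(\varphi)\ge\varepsilon M$ in time $O(e^{c_0M})$.
\end{itemize}
By the sparsification lemma of~\cite{IPZ}, this form of ETH is equivalent to the one stated in terms of the number of variables. Our reductions are deterministic, so the results extend to randomized algorithms if the hypotheses are assumed for them.

Under ETH, a gap is created by the following theorem of Dinur~\cite{DinurPCP}, which builds on work of Ben-Sasson and Sudan~\cite{BenSassonSudan}.

\begin{theorem}\label{th:pcp}
There are constants $\kappa,\varepsilon>0$ and a polynomial time algorithm that maps every formula with a sufficiently large number $M_0$ of clauses to a formula $\varphi$ with $M$ clauses, $M_0\le M\le M_0(\log M_0)^\kappa$, such that $u(\varphi)=0$ if the given formula is satisfiable, and $u(\varphi)\ge\varepsilon M$ otherwise.
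\end{theorem}

\subsection{Reduction to the largest singular value}\label{sec:reduction}
Let $\frac13<\rho^2\le0.35$, and put
\begin{equation}\label{eq:parameters}
D=6\rho^2-1-\rho^4,\qquad p=\frac{3\rho^2-1}{D},\qquad K=1+Dp^2 .
\end{equation}
Then $\frac89\le D\le1$. In this range $p$ is a Lipschitz function of $\rho$ and takes every value in $(0,\frac1{100}]$. We assume from now on that $p\le\frac1{100}$.

For $f\in\mP(U)$ and $i\in U$, write $f=a_i+\sigma_ib_i$ with $a_i,b_i\in\mP(U\setminus\{i\})$. Averaging over $\sigma_i$ gives
\begin{equation}\label{eq:split}
\|N_\rho f\|_4^4=\tfrac12\|N_\rho(a_i+\rho b_i)\|_4^4+\tfrac12\|N_\rho(a_i-\rho b_i)\|_4^4 .
\end{equation}
An induction over the variables is therefore governed by the quantity
\[
\Phi_i(f)=\tfrac12\|a_i+\rho b_i\|_2^4+\tfrac12\|a_i-\rho b_i\|_2^4 .
\]
It can be computed exactly.

\begin{proposition}\label{prop:identity}
Let $\|f\|_2=1$, $w=\|b_i\|_2^2$, $\gamma=\langle a_i,b_i\rangle$, and $\Delta=w(1-w)-\gamma^2$. Then $\Delta\ge0$ and
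\begin{equation}\label{eq:identity}
\Phi_i(f)=K-D(w-p)^2-4\rho^2\Delta .
\end{equation}
\end{proposition}
\begin{proof}
Since $\|a_i\|_2^2=1-w$, the Cauchy--Schwarz inequality gives $\Delta\ge0$. From $\|a_i\pm\rho b_i\|_2^2=1-(1-\rho^2)w\pm2\rho\gamma$ we get
\[
\Phi_i(f)=\bigl(1-(1-\rho^2)w\bigr)^2+4\rho^2\gamma^2=1+2(3\rho^2-1)w-Dw^2-4\rho^2\Delta .
\]
Completing the square yields~\eqref{eq:identity}.
\end{proof}

The first consequence is the usual tensorization of a two-point inequality, cf.~\cite[Ch.~9]{ODonnell}.

\begin{proposition}\label{prop:general bound}
For all $f\in\mP(U)$ it holds $\|N_\rho f\|_4^4\le K^{|U|}\|f\|_2^4$.
\end{proposition}
\begin{proof}
This is clear for $U=\emptyset$. Otherwise let $\|f\|_2=1$ and $i\in U$. By~\eqref{eq:split} and induction, $\|N_\rho f\|_4^4\le K^{|U|-1}\Phi_i(f)$, and $\Phi_i(f)\le K$ by~\eqref{eq:identity}.
\end{proof}

The second consequence is that a step of this induction is nearly tight only if $f$ stores a definite sign in the corresponding variable.

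\begin{proposition}\label{prop:stability}
Let $\|f\|_2=1$ and $\Phi_i(f)\ge K-p^2/100$. Then $\|b_i\|_2^2\le1.11p$, and there is $s_i\in\{-1,1\}$ with
\[
\|b_i-s_i\sqrt p\,a_i\|_2\le\sqrt p/7 .
\]
\end{proposition}
\begin{proof}
As $D\ge\frac89$ and $4\rho^2>1$, identity~\eqref{eq:identity} implies $|w-p|\le0.11p$ and $\Delta\le p^2/100$. Using $p\le\frac1{100}$, we find
\[
0\le w-\gamma^2=w^2+\Delta\le0.0125p .
\]
Hence $0.8775p\le\gamma^2\le1.11p$, and so $\bigl||\gamma|-\sqrt p\bigr|\le0.064\sqrt p$. Choose $s_i$ with $s_i\gamma=|\gamma|$. Then
\[
\|b_i-s_i\sqrt p\,a_i\|_2^2\le w-2\sqrt p\,|\gamma|+p=(w-\gamma^2)+(|\gamma|-\sqrt p)^2\le0.0166p<\frac p{49}.\qedhere
\]
\end{proof}

Now fix a formula $\varphi$, and let $\mE$ be the system from Proposition~\ref{prop:signs}. For $U\subseteq[m]$, let $W(U)$ be the space of all $f\in\mP(U)$ such that, for every equation~\eqref{eq:sign} of $\mE$ with $I\subseteq U$,
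\begin{equation}\label{eq:subspace}
\sum_{i\in I}e_i\,f_{S\cup\{i\}}=0\qquad\text{for all }S\subseteq U\setminus I .
\end{equation}
This space contains the constants. Two further properties follow directly from~\eqref{eq:subspace}.
\begin{enumerate}[(a)]
\item If $f\in W(U)$ and $j\in U$, then $a_j,b_j\in W(U\setminus\{j\})$. Indeed, for $j\notin I$, the conditions with $j\notin S$ are those for $a_j$, and the conditions with $j\in S$ are those for $b_j$.
\item If $f\in W(U)$, then every truncation of $f$ by degree lies in $W(U)$, because each condition involves coefficients of a single degree.
\end{enumerate}

The next proposition is the central step.

\begin{proposition}\label{prop:bad variable}
Let $m-|U|<u(\varphi)$, and let $f\in W(U)$ with $\|f\|_2=1$. Then there is $i\in U$ with $\Phi_i(f)<K-p^2/100$.
\end{proposition}
\begin{proof}
Suppose not. Then Proposition~\ref{prop:stability} provides a sign $s_i$ for every $i\in U$. Consider an equation of $\mE$ with $I\subseteq U$, and let
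\[
g=\sum_{S\subseteq U\setminus I}f_S\,\sigma^S,\qquad
g_i=\sum_{S\subseteq U\setminus I}f_{S\cup\{i\}}\,\sigma^S\quad(i\in I).
\]
The polynomial $g_i-s_i\sqrt p\,g$ is obtained from $b_i-s_i\sqrt p\,a_i$ by deleting all monomials that meet $I$. Its norm is therefore at most $\sqrt p/7$. Further,
\[
\|g\|_2^2\ge1-\sum_{i\in I}\|b_i\|_2^2\ge1-6\cdot0.0111>(6/7)^2 .
\]
Condition~\eqref{eq:subspace} says that $\sum_{i\in I}e_ig_i=0$. Consequently,
\[
\Bigl|\sum_{i\in I}e_is_i\Bigr|\sqrt p\,\|g\|_2
=\Bigl\|\sum_{i\in I}e_i\,(g_i-s_i\sqrt p\,g)\Bigr\|_2\le\frac67\sqrt p .
\]
The integer $\sum_{i\in I}e_is_i$ thus has modulus less than one, and vanishes. So the signs solve all equations with $I\subseteq U$, contradicting Proposition~\ref{prop:signs}(ii).
\end{proof}

\begin{proposition}\label{prop:soundness}
It holds $\Lambda(W([m]))^4\le K^m\exp(-p^2u(\varphi)/101)$.
\end{proposition}
\begin{proof}
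Write $u=u(\varphi)$ and $\theta=1-p^2/(100K)$. We show by downward induction on $j=u,u-1,\dots,0$ that
\[
\Lambda(W(U))^4\le K^{|U|}\theta^{u-j}\qquad\text{whenever } m-|U|=j .
\]
For $j=u$ this follows from Proposition~\ref{prop:general bound}. Let $j<u$ and $f\in W(U)$ with $\|f\|_2=1$. By Proposition~\ref{prop:bad variable}, some $i\in U$ satisfies $\Phi_i(f)\le K\theta$. By~(a), both polynomials $a_i\pm\rho b_i$ belong to $W(U\setminus\{i\})$. Now~\eqref{eq:split} gives
\[
\|N_\rho f\|_4^4\le\Lambda(W(U\setminus\{i\}))^4\,\Phi_i(f)\le K^{|U|-1}\theta^{u-j-1}\cdot K\theta,
\]
which completes the induction. Finally, $K\le1.01$ implies $\theta\le\exp(-p^2/101)$.
\end{proof}

For satisfiable formulas, the bound of Proposition~\ref{prop:general bound} is attained up to a constant by polynomials of low degree. Let $t=\lceil4pm\rceil$, and let $W_t$ be the space of all polynomials in $W([m])$ of degree at most $t$.

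\begin{proposition}\label{prop:completeness}
If $u(\varphi)=0$, then $\Lambda(W_t)\ge\frac12K^{m/4}$.
\end{proposition}
\begin{proof}
Let $s$ be a solution of $\mE$, and put
\[
f=\prod_{i=1}^m\bigl(\sqrt{1-p}+s_i\sqrt p\,\sigma_i\bigr),\qquad
f_S=(1-p)^{(m-|S|)/2}p^{|S|/2}\prod_{i\in S}s_i .
\]
The left side of~\eqref{eq:subspace} is a multiple of $\sum_{i\in I}e_is_i=0$. Hence $f\in W([m])$, and by~(b) its truncation $\tilde f$ to degree at most $t$ lies in $W_t$.

For each single factor of $f$, Proposition~\ref{prop:identity} applies with $w=p$ and $\Delta=0$. By~\eqref{eq:split} and independence of the variables, $\|N_\rho f\|_4^4=K^m$. The numbers $f_S^2$ form the distribution of a random set that contains each index independently with probability $p$. Thus $\|\tilde f\|_2\le1$, and Markov's inequality gives $\|f-\tilde f\|_2^2\le pm/t\le\frac14$. By Proposition~\ref{prop:general bound},
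\[
\|N_\rho\tilde f\|_4\ge\|N_\rho f\|_4-\|N_\rho(f-\tilde f)\|_4\ge K^{m/4}-\tfrac12K^{m/4}.\qedhere
\]
\end{proof}

Together, these propositions yield a family of reductions with one free parameter.

\begin{theorem}\label{th:reduction}
Let $\varphi$ be a formula with $M$ clauses, and let $1/h$ be an integer with $100\le1/h\le M$. Put $n=\lfloor\exp(60hM\log(1/h))\rfloor$. In time $O(n^{C})$, where $C$ is an absolute constant, one can compute a rational tensor $\mF\in\R^{n\times n\times n}$ such that
\[
\lambda^*(\mF)\ge\tfrac14\quad\text{if }u(\varphi)=0,
\qquad\text{and}\qquad
\lambda^*(\mF)\le\exp\bigl(-h^2u(\varphi)/1000\bigr)\quad\text{in any case.}
\]
\end{theorem}
\begin{proof}
Choose a rational $\rho$ of bit length $O(\log(1/h))$ for which $h/2\le p\le h$. It can be found on a grid of spacing proportional to $h$. Let $\mF=K^{-3M}\mF_{W_t}$. Since $m=6M$, Proposition~\ref{prop:tensor} gives $\lambda^*(\mF)=K^{-m/2}\Lambda(W_t)^2$. This is at least $\frac14$ if $u(\varphi)=0$, by Proposition~\ref{prop:completeness}. As $W_t\subseteq W([m])$, it is at most $\exp(-p^2u(\varphi)/202)$ by Proposition~\ref{prop:soundness}, and $p^2\ge h^2/4$.

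We have $pm\ge1$, so $4pm\le t\le5pm$ and $2t\le m$. The dimension of each mode is
\[
\sum_{j\le2t}\binom mj\le\Bigl(\frac{em}{2t}\Bigr)^{2t}\le p^{-10pm}\le\exp\bigl(60hM\log(1/h)\bigr).
\]
It is also at least $m$. We pad the tensor with zeros to size $n$.

The space $W_t$ is the kernel of an explicit integer matrix with at most $n$ columns and $O(m^2n)$ rows. So the rational projector $\Pi$ can be computed in time polynomial in $n$. The same then holds for the entries of~\eqref{eq:tensor}, which are
\[
(\mF_{W_t})_{S_1,S_2,S_3}=\sum_{A\,\triangle\,B=S_3}\rho^{|A|+|B|}\,\Pi_{A,S_1}\Pi_{B,S_2},
\]
where $\triangle$ is the symmetric difference and $|A|,|B|\le t$.
\end{proof}

Suitable choices of $h$ now give the main result.

\begin{theorem}\label{th:main}
The following holds for the largest singular value $\lambda^*$ of $n\times n\times n$ tensors.
\begin{enumerate}[\upshape(i)]
\item Assume ETH. There is $c>0$ such that no polynomial time algorithm approximates $\lambda^*$ within the factor $n^{1/(\log\log n)^c}$.
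\item Assume ETH, and let $\alpha,\beta>0$ with $\alpha+\beta<1$. No algorithm with running time $L^{O((\log n)^\beta)}$ approximates $\lambda^*$ within the factor $\exp((\log n)^\alpha)$.
\item Assume Gap-ETH. There is $c>0$ such that, for every sufficiently small $\delta>0$, no algorithm with running time $O(L^{c/(\delta\log^2(1/\delta))})$ approximates $\lambda^*$ within the factor $n^\delta$. In particular, no polynomial time algorithm achieves a factor $n^{o(1)}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $h^2M\to\infty$ and
\begin{equation}\label{eq:criterion}
\log R(n)\le\varepsilon h^2M/2000 .
\end{equation}
Apply an algorithm with factor $R$ to the tensor from Theorem~\ref{th:reduction}. Its output is at least $\frac14\exp(-\varepsilon h^2M/2000)$ if $u(\varphi)=0$, and at most $\exp(-\varepsilon h^2M/1000)$ if $u(\varphi)\ge\varepsilon M$. For large $M$ it therefore distinguishes the two cases. Note that $L=O(n^C)$.

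(i) Starting from a formula with $M_0$ clauses, compute $\varphi$ by Theorem~\ref{th:pcp}, and take $1/h=\lceil(\log M)^{\kappa+1}\rceil$. Then
\[
\log n=O\Bigl(\frac{M\log\log M}{(\log M)^{\kappa+1}}\Bigr)=o(M_0),\qquad\log\log n\sim\log M .
\]
For $c=\kappa+2$ and $R=n^{1/(\log\log n)^c}$ we get
\[
\frac{\log R}{h^2M}\le\frac{60\log(1/h)}{h\,(\log\log n)^{\kappa+2}}=O\Bigl(\frac{\log\log M}{\log M}\Bigr),
\]
so~\eqref{eq:criterion} holds for large $M$. A polynomial time algorithm would decide satisfiability in time $n^{O(1)}=e^{o(M_0)}$, contrary to ETH.

(ii) Use Theorem~\ref{th:pcp} again. Fix $\beta'$ with $\beta<\beta'<1-\alpha$, and take $1/h=\lceil M^{\beta'/(1+\beta')}\rceil$. Then
\[
\log n=M^{1/(1+\beta')+o(1)},\qquad h^2M=M^{(1-\beta')/(1+\beta')+o(1)} .
\]
Since $\alpha<1-\beta'$, condition~\eqref{eq:criterion} holds for large $M$. The total running time is
\[
\exp\bigl(O((\log n)^{1+\beta})\bigr)=\exp\bigl(M^{(1+\beta)/(1+\beta')+o(1)}\bigr)=e^{o(M_0)},
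\]
again contrary to ETH.

(iii) Let $c_0,\varepsilon$ be the constants in Gap-ETH, and let $A=120000/\varepsilon$. For small $\delta$ there is an integer $1/h\ge100$ with
\[
\delta\le A\delta\log(1/\delta)\le h\le2A\delta\log(1/\delta).
\]
Then $\delta\log n\le60\,\delta hM\log(1/\delta)\le60h^2M/A$, which is~\eqref{eq:criterion} for $R=n^\delta$. Moreover, $\log n\le120A\,\delta\log^2(1/\delta)M$. If $\delta$ is so small that $c/(\delta\log^2(1/\delta))\ge1$, the reduction and the algorithm together take time $O(\exp(120ACcM))$. For $c=c_0/(120AC)$ this contradicts Gap-ETH. The last assertion follows because $c/(\delta\log^2(1/\delta))\to\infty$ as $\delta\to0$.
\end{proof}

Theorem~\ref{th:main} applies in particular to the HOPM with polynomially many sweeps and restarts, whatever efficient rule supplies the starting guesses. Under Gap-ETH, every such scheme has an exponent $\delta>0$ such that, on infinitely many tensors, the value it reaches is below $n^{-\delta}\lambda^*$.

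\section{On generalizations to other norms and to tensors with a tight unfolding bound}\label{sec:generalizations}

The values of the constants in Theorem~\ref{th:reduction} played no role in the proof of Theorem~\ref{th:main}. It suffices to have a reduction of size and running time $\exp(O(hM\log(1/h)))$ that separates satisfiable formulas from the others by a factor $\Omega(\exp(\Omega(h^2u(\varphi))))$. In this section we give such reductions for related problems.

\subsection{Symmetric tensors, higher orders, and the $2\to4$ norm}
For a matrix $A$ let
\[
\|A\|_{2\to4}=\max_{\|x\|=1}\Bigl(\sum_j(Ax)_j^4\Bigr)^{1/4}.
\]

\begin{theorem}\label{th:other norms}
The three statements of Theorem~\ref{th:main} also hold, with other constants,
\begin{enumerate}[\upshape(i)]
\item for the largest singular value of symmetric $n\times\dots\times n$ tensors of any fixed order $d\ge3$;
\item for the $2\to4$ norm of $n\times n$ matrices.
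\end{enumerate}
\end{theorem}
\begin{proof}
(i) Take $\mF$ from Theorem~\ref{th:reduction}, and consider the homogeneous polynomial $F(x^1,x^2,x^3)\,y^{d-3}$ of degree $d$ in $(x^1,x^2,x^3,y)\in\R^{3n+1}$. Its maximum modulus on the unit sphere is $c_d\lambda^*(\mF)$, where $c_d>0$ depends only on $d$. By Banach's theorem~\cite{Banach}, the maximum modulus of a form on the Euclidean unit sphere equals the spectral norm of its symmetric coefficient tensor.

(ii) We replace the cube by a small sample on which fourth moments are exact, using the Gilbert--Varshamov construction. Keep the notation of Theorem~\ref{th:reduction}. There are at most $n^2$ subsets of $[m]$ of size at most $4t$. Let $\ell$ be the least multiple of four with $2^\ell>n^2$. Choose $v_1,\dots,v_m\in\mathbb F_2^\ell$ successively, each different from all sums of fewer than $4t$ earlier ones. Then no nonempty set of at most $4t$ of these vectors sums to zero.

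For $\xi\in\mathbb F_2^\ell$ define a point of the cube by $\sigma(\xi)_i=(-1)^{\xi\cdot v_i}$. The average of $\sigma(\xi)^S$ over $\xi$ vanishes for $1\le|S|\le4t$. So averaging over these points agrees with $\E$ on polynomials of degree at most $4t$. The rational matrix $A$ of the map
\[
f\mapsto2^{-\ell/4}\bigl((N_\rho\Pi f)(\sigma(\xi))\bigr)_{\xi\in\mathbb F_2^\ell}
\]
therefore satisfies $\|A\|_{2\to4}=\Lambda(W_t)$. It has at most $16n^2$ rows and at most $n$ columns, and can be padded to a square matrix. Propositions~\ref{prop:soundness} and~\ref{prop:completeness} give the required separation.
\end{proof}

\subsection{The unfolding bound}
Let $\bF$ be the $n\times n^2$ unfolding of $\mF$, which maps $x^1\otimes x^2$ to the vector $F(x^1,x^2,\cdot)$. Its largest singular value $\|\bF\|$ is an easily computed upper bound for $\lambda^*(\mF)$. One might hope that the problem becomes easier when this bound is nearly attained. The next theorem shows that it does not. Its proof uses a different encoding, based on the unambiguous discrimination of nonorthogonal vectors~\cite{Ivanovic}.

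\begin{theorem}\label{th:unfolding}
Fix $0<\eta<1$, and let $\varphi$ and $h$ be as in Theorem~\ref{th:reduction}. In time $\exp(O(hM\log(1/h)))$ one can compute a rational tensor $\mF$ of order three with $\|\bF\|\le1$ such that
\[
\lambda^*(\mF)\ge1-\eta\quad\text{if }u(\varphi)=0,
\qquad\text{and}\qquad
\lambda^*(\mF)\le\exp\bigl(-h^2u(\varphi)/256\bigr)\quad\text{in any case.}
\]
Hence the statements of Theorem~\ref{th:main} hold already for the task of distinguishing $\lambda^*\ge1-\eta$ from $\lambda^*\le1/R$ among tensors with $\|\bF\|\le1$, where $R$ is the respective factor.
\end{theorem}
\begin{proof}
\emph{The local map.} Choose $p\in[h/2,h]$ such that $\sqrt p$ and $\sqrt{1-p}$ are rational numbers of bit length $O(\log(1/h))$, using the rational parametrization of the circle. Let $(H_{aj})$, with $a=1,\dots,4$ and $j=0,\dots,3$, be a Hadamard matrix with $H_{a0}=1$. Define $B\colon\R^{\{0,\dots,3\}}\to\R^{\{0,\dots,4\}}$ by
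\[
(B\xi)_0=\sqrt{1-p}\,\xi_0,\qquad
(B\xi)_a=\frac12\Bigl(\sqrt p\,\xi_0+\sum_{j=1}^3H_{aj}\xi_j\Bigr)\quad(a=1,\dots,4).
\]
This map is an isometry, and so
\begin{equation}\label{eq:forced}
(B\xi)_0^2\le(1-p)\|B\xi\|^2\qquad\text{for all }\xi .
\end{equation}
For $a=1,\dots,4$ consider the unit vector
\[
\xi^a=(1+3p)^{-1/2}\bigl(1,\sqrt p\,H_{a1},\sqrt p\,H_{a2},\sqrt p\,H_{a3}\bigr).
\]
By orthogonality of the rows of $H$, the vector $B\xi^a$ is supported on $\{0,a\}$. The squared norm outside the coordinate $0$ is at most $3p$ for $\xi^a$, and at most $4p$ for $B\xi^a$.

\emph{The tensor.} Let the labels $1,2,3$ of a clause point to its three literals, and let the label $4$ point to the first literal again. Labeled clauses $(C,a)$ and $(C',b)$ \emph{conflict} if they point to complementary literals, or if $C=C'$ and $a\ne b$. Two strings $\omega,\omega'\in\{0,\dots,4\}^M$, indexed by the clauses, are \emph{compatible} if there is no conflicting pair $(C,\omega_C)$, $(C',\omega'_{C'})$ with $\omega_C,\omega'_{C'}\ne0$. For $x^1,x^2\in(\R^4)^{\otimes M}$, and $x^3$ indexed by the compatible pairs, put
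\[
G(x^1,x^2,x^3)=\sum_{\omega,\omega'\text{ compatible}}(B^{\otimes M}x^1)_\omega\,(B^{\otimes M}x^2)_{\omega'}\,x^3_{\omega,\omega'} .
\]
The unfolding of this form is an isometry followed by a coordinate projection, so it has norm at most one.

Let $t=\lceil40pM/\eta^2\rceil$. We define $\mF$ as the subtensor in which each of the four strings involved (the indices of $x^1$ and $x^2$, and $\omega,\omega'$) has at most $t$ nonzero entries. Then $\|\bF\|\le1$. The number of admissible strings is at most
\[
\sum_{j\le t}\binom Mj4^j\le h^{-t}(1+4h)^M=\exp\bigl(O(hM\log(1/h))\bigr),
\]
and every entry of $\mF$ is a product of $2M$ entries of $B$. This proves the bound on the running time.

\emph{Satisfiable formulas.} Fix a satisfying assignment, and let $a(C)$ point to a true literal of $C$. Put $x=\bigotimes_C\xi^{a(C)}$ and $z=(B^{\otimes M}x)\otimes(B^{\otimes M}x)$. The unit vector $z$ is supported on compatible pairs, so $G(x,x,z)=1$. By Markov's inequality, the restriction to admissible strings changes $x$ by at most $\sqrt{3pM/t}$ and $z$ by at most $\sqrt{8pM/t}$ in norm. Therefore
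\[
\lambda^*(\mF)\ge1-(2\sqrt3+\sqrt8)\sqrt{pM/t}\ge1-\eta .
\]

\emph{The upper bound.} It suffices to bound $G$. For unit vectors $x^1,x^2$, draw $\omega$ and $\omega'$ independently with probabilities $(B^{\otimes M}x^1)_\omega^2$ and $(B^{\otimes M}x^2)_{\omega'}^2$. Then $\|G(x^1,x^2,\cdot)\|^2$ is the probability that they are compatible. Every fiber of $B^{\otimes M}x^1$ lies in the range of $B$. By~\eqref{eq:forced}, we thus have $\omega_C\ne0$ with probability at least $p$, conditionally on all other entries of $\omega$, and hence conditionally on any subset of them. The same holds for $\omega'$.

We reveal entries in rounds. Suppose that the entries of both strings have been revealed on a set $Q$ of fewer than $u(\varphi)$ clauses, where each choice depended only on values seen earlier. Conditionally on these values, $\omega$ and $\omega'$ are still independent. For each $C\notin Q$ choose nonzero labels $a(C)$ and $b(C)$ such that each of the events $\omega_C=a(C)$ and $\omega'_C=b(C)$ has conditional probability at least $p/4$.

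There must be $C,C'\notin Q$ for which $(C,a(C))$ and $(C',b(C'))$ conflict. Otherwise $a=b$ outside $Q$, and the literals pointed to contain no complementary pair. Making them true would falsify at most $|Q|<u(\varphi)$ clauses. We reveal the entries at $C$ and $C'$ in both strings. With conditional probability at least $p^2/16$ this exhibits a conflict.

Each round adds at most two clauses to $Q$, so $\lceil u(\varphi)/2\rceil$ rounds can be carried out. The probability of compatibility is therefore at most $(1-p^2/16)^{u(\varphi)/2}$, and
\[
\lambda^*(\mF)\le\exp\bigl(-p^2u(\varphi)/64\bigr)\le\exp\bigl(-h^2u(\varphi)/256\bigr).\qedhere
\]
\end{proof}

The proof is equally valid for complex vectors, with squared moduli in place of squares. In the language of quantum information, $\bF^{\mathsf T}\bF$ is the acceptance operator of a test in which two parties measure separately, and $(\lambda^*)^2$ is its largest acceptance probability on separable states. Theorem~\ref{th:unfolding} thus gives almost polynomial hardness of the best separable state problem for such tests. For a constant gap, which corresponds to $h$ of order $M^{-1/2}$, hardness was proved by Natarajan and Zhang~\cite{NatarajanZhang}, following Chen and Drucker~\cite{ChenDrucker}. At that end of the range the algorithm of Brand\~ao, Christandl, and Yard~\cite{BCY} runs in time $\exp(O(\log^2n))$, so the trade-off obtained here is essentially sharp there.

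Two questions are not settled by these results. Both constructions gain a factor $\exp(\Theta(h^2M))$ at the price of a dimension $\exp(\Theta(hM\log(1/h)))$. The exponent $\delta$ in Theorem~\ref{th:main}(iii) therefore depends on the degree of the polynomial running time, and we do not obtain one fixed $\delta>0$ that works against all polynomial time algorithms. For the same reason, the tensors have superpolynomial size whenever the gap is a constant, so the argument does not prove NP-hardness of approximation within a constant factor.

\end{document}
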